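\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BS}{\operatorname{BS}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title{Generic blow up for axisymmetric $C^{1,\alpha}$ Euler flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Elgindi has shown that axisymmetric $C^{1,\alpha}$ solutions of the 3D Euler equation can blow up in finite time. Elgindi, Ghoul and Masmoudi proved stability of his singularity under perturbations that are odd in the axial variable and small in a singular weighted norm, and asked whether such conditions can be removed. For small $\alpha$, we exhibit a ball of blow up data in the usual $C^{1,\alpha}\cap L^2$ norm on axisymmetric fields. Swirl is allowed and no reflection symmetry is imposed. We then show that an open and dense set of decaying axisymmetric $C^{1,\alpha}$ data leads to finite time blow up. The proof carries over to the true Biot-Savart law an idea that Kiselev and Yang introduced for a 1D model with a sign changing kernel.
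\end{abstract}
\maketitle

\section{Introduction}

In terms of the vorticity, the incompressible Euler equation on $\R^3$ reads
\begin{align}
&\partial_t\omega+u\cdot\nabla\omega=\omega\cdot\nabla u,\label{euler}\\
&u(x)=\BS[\omega](x):=\frac1{4\pi}\int\frac{\omega(y)\times(x-y)}{|x-y|^3}\,dy.\label{bs}
\end{align}
It is locally well-posed for $u_0\in C^{1,\alpha}\cap L^2$, $0<\alpha<1$. We write $T^*(u_0)$ for the lifespan and $(r,\theta,x_3)$ for cylindrical coordinates. A field is axisymmetric if its components $u_r,u_\theta,u_3$ do not depend on $\theta$, and it has no swirl if $u_\theta=0$. Suitably decaying flows without swirl are global when $\alpha\ge1/3$ \cite{UY,Danchin,SWZ}.

Elgindi \cite{Elgindi} constructed flows without swirl that blow up when $\alpha$ is small; another construction is given in \cite{CMZ}. The whole range $\alpha<1/3$ has since been reached by Shkoller \cite{Shkoller}, Chen \cite{Chen}, Shao, Wei, Zhang and Zhang \cite{SWZZ}, and Bang and Cheskidov \cite{BC}. Blow up from smooth data was proved by Chen and Hou \cite{ChenHou} in the presence of a boundary. Smooth examples without boundary appear in the recent preprints \cite{OpenAI,Zheng,ABC}; see also \cite{swirl1,swirl2} for axisymmetric flows with swirl.

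Much less is known about the size of the set of data that blow up. Elgindi, Ghoul and Masmoudi \cite{EGM} proved that the solution of \cite{Elgindi} is stable under axisymmetric perturbations of a special kind: they are odd in $x_3$, and they vanish to high order at the singular point, so that they are more regular than the solution itself. In \cite[Section 1.4]{EGM} the authors ask whether blow up persists on a whole neighborhood in a natural topology, and single out the removal of these conditions as a problem. The stability theorem of \cite{Shkoller} holds for all $\alpha<1/3$, but it concerns odd data without swirl and uses a weighted topology. To our knowledge, no open set of blow up data has been found among axisymmetric $C^{1,\alpha}$ fields, even among those without swirl.

Oddness serves two purposes in these works. It fixes the singular point, and it gives a sign to the Biot-Savart integral for the strain at that point. Without it the singular point travels, the interface between positive and negative vorticity bends, and part of the vorticity works against blow up. Moreover, a perturbation that is merely small in $C^{1,\alpha}$ has the same relative size at every scale, so convergence to a profile should not be expected.

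In this paper we show that blow up is nevertheless stable, and in fact typical. Set $\|u\|=\|u\|_{C^{1,\alpha}(\R^3)}+\|u\|_{L^2(\R^3)}$. Fix smooth functions $\Theta:[-1,1]\to[-1,1]$ and $\chi:[0,\infty)\to[0,1]$ such that $\Theta(s)=\sgn s$ for $|s|\ge1/80$, $\chi=1$ on $[0,1]$, and $\chi=0$ on $[2,\infty)$. Define
\begin{equation}\label{w0}
w_0=\BS\big[-2\alpha\,r^\alpha\,\Theta(x_3/|x|)\,\chi(|x|)\,e_\theta\big].
\end{equation}

\begin{theorem}\label{thmopen}
There is $\alpha_0>0$ such that for each $0<\alpha<\alpha_0$ one can find $\delta_0>0$ with the following property. If $u_0$ is axisymmetric and divergence free and $\|u_0-w_0\|\le\delta_0$, then
\[
T^*=T^*(u_0)\le\frac{20}9,\qquad\int_0^{T^*}\|\omega(\cdot,t)\|_{L^\infty}\,dt=\infty.
\]
Moreover, there is a point $x_*$ on the axis such that $\omega$ stays bounded in $C^\alpha$ outside every neighborhood of $x_*$ as $t\to T^*$.
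\end{theorem}

Let $\mathcal X^\alpha$ be the Banach space of axisymmetric divergence free fields with $\|u\|<\infty$ and $\|u\|_{C^{1,\alpha}(|x|>L)}\to0$ as $L\to\infty$.

\begin{theorem}\label{thmgeneric}
Let $0<\alpha<\alpha_0$. The set $\{u_0\in\mathcal X^\alpha:T^*(u_0)<\infty\}$ contains an open and dense subset of $\mathcal X^\alpha$. The same is true within the subspace of fields without swirl.
\end{theorem}

\noindent\textit{Remark.} Theorem \ref{thmopen} removes both conditions of \cite{EGM}, for the datum \eqref{w0} rather than for the profile of \cite{Elgindi}. We do not treat perturbations that break axial symmetry, and the argument needs $\alpha$ to be small. Smooth fields are not dense in $\mathcal X^\alpha$, so Theorem \ref{thmgeneric} does not conflict with global regularity of smooth flows without swirl.

\medskip
The method comes from the work of Kiselev and Yang \cite{KY} on a 1D model of the Boussinesq system whose Biot-Savart kernel changes sign. They pass to the variable $z=-\log x$ and study the $z$-derivative of the flow map. A continuity argument shows that the competing contributions to its growth have a positive balance, and blow up follows by comparison with an equation of the form $\partial_tf=c\int_0^t\exp(\int^zf)$. No profile is involved. We apply this scheme to the deformation $\mu$ accumulated at a given distance from a particle on the axis. Its derivative $f$ across scales satisfies $\partial_tf=k\exp(\int f)$, and all we need to know about $k$ is that it lies between $0.9$ and $1.1$. This equation forces blow up. It also yields a bounded quantity that increases along trajectories fast enough to absorb every error term.

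We borrow several other ideas. The splitting of the velocity into a hyperbolic main term and a remainder goes back to Kiselev and \v Sver\'ak \cite{KS}. The use of $\alpha$ as a small parameter and of the variable $|x|^\alpha$ is due to Elgindi \cite{Elgindi}; see also the models in \cite{DE}. Data with the cusp $r^\alpha\sgn x_3$ were treated in Lagrangian terms by Shkoller \cite{Shkoller}. Comparison with the Liouville equation was used for other Euler-Arnold equations in \cite{BPV}. Placing a perturbation far from a given flow is a familiar device, see for instance \cite{BL}.

\section{Local well-posedness and the axisymmetric equations}\label{seclwp}

We denote by $B(x,L)$ a ball, by $B_L$ a ball centered at $0$, and by $[\,\cdot\,]_\alpha$ the H\"older seminorm. Constants $C$ depend only on $\Theta$ and $\chi$, while $C_\alpha$ may also depend on $\alpha$. We always assume $\alpha\le1/10$.

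We use the following classical facts \cite{BKM}, \cite[Chapter 7]{BCD}. Each divergence free $u_0\in C^{1,\alpha}\cap L^2$ generates a unique maximal solution
\[
u\in L^\infty_{\rm loc}([0,T^*);C^{1,\alpha})\cap C([0,T^*);C^1\cap L^2).
\]
It conserves the $L^2$ norm and preserves axial symmetry, and \eqref{euler} holds along its trajectories. If $T^*<\infty$, then $\int_0^{T^*}\|\omega\|_{L^\infty}dt=\infty$.

We also need three standard elliptic estimates. If $h\in C^\alpha$ is supported in $B_{4\rho}$ and $0<\ell\le\rho$, then
\begin{align}
[\nabla\BS[h]]_\alpha&\le C_\alpha[h]_\alpha,\label{schauder}\\
\|\nabla\BS[h]\|_{L^\infty}&\le C\|h\|_{L^\infty}\big(1+\log(\rho/\ell)\big)+C\alpha^{-1}\ell^\alpha[h]_\alpha.\label{logest}
\end{align}
The second is obtained by splitting the singular integral at distance $\ell$. For divergence free $u$,
\begin{equation}\label{interior}
\|u\|_{C^{1,\alpha}(B(x,1/2))}\le C_\alpha\big(\|\curl u\|_{C^\alpha(B(x,1))}+\|u\|_{L^2}\big).
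\end{equation}

For an axisymmetric solution, put
\[
b=u_re_r+u_3e_3,\quad W=\curl b=\omega_\theta e_\theta,\quad Z=\omega_re_r+\omega_3e_3,\quad\kappa=\frac{u_r}r,\quad\sigma=\frac{u_\theta}r.
\]
The field $b$ is the average of $u$ and its mirror image in the plane $x_2=0$. Hence $b$ is divergence free and of class $C^{1,\alpha}$, and on axisymmetric sets the $C^\alpha$ norms of $W$ and $Z$ are bounded by that of $\omega$. The formula
\begin{equation}\label{kappaformula}
(\kappa,\sigma)=\int_0^1\partial_1(u_1,u_2)(sr,0,x_3)\,ds
\end{equation}
shows that $\kappa,\sigma\in C^\alpha$. The fields $W$ and $e_3\times Z=\omega_re_\theta$ vanish on the axis. When using this, we note that each $x$ lies within distance $2r$ of a point of the axis with the same modulus. With $D_t=\partial_t+b\cdot\nabla$, the axisymmetric Euler equations give
\begin{equation}\label{system}
D_tr=\kappa r,\qquad D_t\sigma=-2\kappa\sigma,\qquad D_tZ=(\nabla b)Z,\qquad D_tW=\kappa W-2\sigma\,e_3\times Z.
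\end{equation}

If $f$ is any bounded, compactly supported axisymmetric function, then $fe_\theta$ is divergence free. So $\BS[fe_\theta]$ is an axisymmetric field without swirl whose curl is $fe_\theta$. In particular $w_0\in\mathcal X^\alpha$ has no swirl, $[\curl w_0]_\alpha\le C\alpha$, and $0<\|w_0\|_{L^2}\le C\alpha$.

The first bound in the next lemma is due to Shirota and Yanagisawa \cite{SY}.

\begin{lemma}\label{lemkappa}
Let $f$ be axisymmetric and compactly supported with $|f|\le ar^\alpha$, and let $\kappa_f=r^{-1}\BS[fe_\theta]\cdot e_r$. Then
\[
|\kappa_f(x)|\le\int\frac{|f(y)|}{r(y)\,|x-y|^2}\,dy,\qquad[\kappa_f]_\alpha\le\frac{Ca}\alpha.
\]
Also, for all $x$ and $\ell>0$,
\begin{equation}\label{morrey}
\int_{B(x,\ell)}\frac{r(y)^{\alpha-1}}{|x-y|}\,dy\le C\ell^{1+\alpha},\qquad\int_{B(x,\ell)}\frac{r(y)^{\alpha-1}}{|x-y|^2}\,dy\le\frac{C\ell^\alpha}\alpha.
\end{equation}
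\end{lemma}

\begin{proof}
The integral of $r^{\alpha-1}$ over any ball of radius $\ell$ is at most $C\ell^{2+\alpha}$. Summing over dyadic shells gives \eqref{morrey}, as well as $\int_{|x-y|>\ell}r(y)^{\alpha-1}|x-y|^{-3}dy\le C\ell^{\alpha-1}$.

It is enough to consider points $x=(r,0,x_3)$. Let $\vartheta$ be the polar angle of $y$. Integration by parts in $\vartheta$ gives
\[
\kappa_f(x)=\frac1{4\pi r}\int\frac{(x_3-y_3)\cos\vartheta}{|x-y|^3}f(y)\,dy=\int\mathcal K(x-y)\frac{f(y)}{r(y)}\,dy,\qquad\mathcal K(z)=\frac{3z_2^2z_3}{4\pi|z|^5}.
\]
Since $|\mathcal K(z)|\le|z|^{-2}$, the first bound follows. To compare two points at distance $d$, use \eqref{morrey} on $|x-y|\le2d$ and $|\nabla\mathcal K(z)|\le C|z|^{-3}$ on the complement.
\end{proof}

\section{Warming-up: A Liouville equation with a rough coefficient}

Let us first describe the mechanism informally. Suppose that at distance $\rho$ from a point of the axis the velocity is close to $U(\rho,t)\,(x_1,x_2,-2x_3)$, where $U$ varies slowly in $\log\rho$. By \eqref{system}, in the absence of swirl $\omega_\theta/r^\alpha$ is amplified by the factor $e^\mu$, where $\mu=(1-\alpha)\int_0^tU\,ds$. For the datum \eqref{w0}, the Biot-Savart law returns $U\approx\alpha\int_\rho^1s^{\alpha-1}e^{\mu(s,t)}ds$. In the variable $\zeta=1-\rho^\alpha$ this reads
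\begin{equation}\label{liouville}
\partial_t\partial_\zeta\mu=k(\zeta,t)\,e^\mu,\qquad\mu(\zeta,0)=\mu(0,t)=0,
\end{equation}
with $k\approx1$. If $k=1$, then $e^\mu=(1-t\zeta/2)^{-2}$, and the solution cannot exist on $0\le\zeta<1$ beyond $t=2$.

For the Euler equation we will have no control of the derivatives of $k$. The next lemma shows that none is needed.

\begin{lemma}\label{lemliou}
Let $\mu$ be a classical solution of \eqref{liouville} on $[0,1)\times[0,T]$, where $k$ is continuous and $0.9\le k\le1.1$. Set $P(\zeta,t)=\int_0^te^{\mu(\zeta,s)}ds$. Then $T\le20/9$, and
\[
(1-\zeta)P\le\frac{20}9,\qquad0\le\partial_\zeta\mu\le1.1P,\qquad0\le\partial_\zeta P\le0.55P^2,\qquad0\le P\,\partial_t\mu\le4e^\mu.
\]
\end{lemma}

\begin{proof}
Integrating \eqref{liouville} in $t$ gives $0.9P\le\partial_\zeta\mu\le1.1P$. Since $\partial_\zeta P=\int_0^t\partial_sP\,\partial_\zeta\mu\,ds$, we obtain
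\[
0.45P^2\le\partial_\zeta P\le0.55P^2.
\]
For $t>0$ the function $1/P$ is positive on all of $[0,1)$, and its derivative is at most $-0.45$. Hence $1/P\ge0.45(1-\zeta)$. At $\zeta=0$ we have $P=t$, so $T\le20/9$.

Integrating \eqref{liouville} in $\zeta$ shows that $q=Pe^{-\mu}\partial_t\mu$ is nonnegative and vanishes at $\zeta=0$. Moreover,
\[
\partial_\zeta q\le P\,(0.55q+1.1-0.9q).
\]
Therefore $q\le1.1/0.35<4$.
\end{proof}

\section{The Euler equation without reflection symmetry}\label{secmain}

\noindent\textbf{Assumptions and parameters.}
We will use a large absolute constant $K$, then take $\alpha$ small depending on $K$, and finally take $\delta$ small depending on $\alpha$. The constants $C$ depend on none of the three.

Let $u$ be an axisymmetric solution and let $T<T^*$. In this section we assume that
\begin{align}
\|u_0-w_0\|_{C^{1,\alpha}(B_{1000})}&\le\delta,\label{H1}\\
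\|u(t)\|_{L^2(B_{1000})}&\le2\|w_0\|_{L^2}\quad\text{for }t\le T,\label{H2}\\
\|\omega(t)\|_{C^\alpha(4\le|x|\le1000)}&\le\alpha^2\quad\text{for }t\le T.\label{H3}
\end{align}
The last two conditions will be verified in Section \ref{secglue}. Let $c(t)$ be the trajectory that starts at the origin. It stays on the axis.

\begin{proposition}\label{proplocal}
If $\alpha$ and then $\delta$ are small enough, \eqref{H1}--\eqref{H3} imply $T\le20/9$. In addition, for $t\le T$ we have $|c(t)|\le1/2$, $|b|\le C\alpha$ on $B_{100}$, and
\[
\|\omega(t)\|_{C^\alpha(\epsilon\le|x-c(t)|\le10)}\le C_{\alpha,\epsilon}\qquad\text{for every }\epsilon>0.
\]
\end{proposition}

For the rest of the section we move the origin to $c(t)$ and keep the names of all the fields. Particles then move with velocity $v=b-b(0,t)$, and \eqref{system} holds with $D_t=\partial_t+v\cdot\nabla$. We write $\rho=|x|$ and $A=\operatorname{diag}(1,1,-2)$, and we regard functions of $\rho$ as functions of $x$. Define
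\[
U(\rho,t)=-\frac3{8\pi}\int_{\rho<|y|<1}\frac{r(y)\,y_3}{|y|^5}\,\omega_\theta(y,t)\,dy,\qquad\mu(\rho,t)=(1-\alpha)\int_0^tU(\rho,s)\,ds,
\]
so that $U=\mu=0$ for $\rho\ge1$. Put $R=\min(\rho,1)^\alpha$ and
\[
J=R\int_0^te^\mu ds,\qquad F=t+J,\qquad G=\partial_tF=1+Re^\mu,\qquad\eta=\sqrt\alpha\,e^{K\min(F,5)}.
\]
The normalized vorticity is defined for $r>0$ by
\[
g=-\frac{\omega_\theta}{2\alpha r^\alpha e^\mu}.
\]
By \eqref{system}, it satisfies
\begin{equation}\label{geq}
D_tg=\big((1-\alpha)(\kappa-U)-v\cdot\nabla\mu\big)g+\frac{\sigma\omega_r}{\alpha r^\alpha e^\mu}.
\end{equation}

The proof of Proposition \ref{proplocal} is a continuity argument. In Lemmas \ref{lemscalar}--\ref{lemswirl} we work on an interval $[0,t_1]\subset[0,T]$ on which $|c(t)|\le1/2$ and
\begin{gather}
|g|\le2,\quad\text{and}\quad|g-\chi(\rho)\sgn x_3|\le\eta\ \text{ where }|x_3|\ge\rho/20\qquad(r>0,\ \rho\le900),\label{A1}\\
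|\nabla v-UA|\le\alpha^{-1/2}(1+\alpha\mu)\,G\qquad(0<\rho\le100).\label{A2}
\end{gather}
The plan is as follows. Condition \eqref{A1} prescribes no sign near the equator, but it keeps the net contribution of each sphere to $U$ positive, so Lemma \ref{lemliou} applies. We deduce that $G$ has a bounded integral along every trajectory, and this controls the first term in \eqref{geq}. Condition \eqref{A2} serves only to handle the swirl term, and is not used in the first two lemmas.

\begin{lemma}\label{lemscalar}
We have $t_1\le20/9$, $U\ge0$, $\mu\ge0$, $F<5$ and $JU\le5G$. Moreover,
\begin{equation}\label{slow}
0\le-\rho\,\partial_\rho\mu\le1.1\alpha J\le3\alpha,\qquad|\rho\,\partial_\rho F|\le3\alpha J,\qquad|\rho\,\partial_\rho U|\le2\alpha Re^\mu.
\end{equation}
\end{lemma}

\begin{proof}
For $\rho\le1$ and $\zeta=1-\rho^\alpha$, the definitions show that $\mu$ solves \eqref{liouville} with
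\[
k=\frac{3(1-\alpha)}{4\pi}\int_{|n|=1}g(\rho n,t)\,r(n)^{1+\alpha}\,n_3\,dS(n).
\]
If $g$ is replaced by $\sgn n_3$, this expression equals $3(1-\alpha)/(3+\alpha)$. By \eqref{A1}, the replacement costs at most $\eta\le\sqrt\alpha e^{5K}$ on $|n_3|\ge1/20$, and at most $9/800$ on the rest of the sphere. Thus $0.9\le k\le1.1$ for small $\alpha$. Since $R=1-\zeta$, $J=RP$ and $\rho\,\partial_\rho=-\alpha R\,\partial_\zeta$, all the claims follow from \eqref{liouville} and Lemma \ref{lemliou}. For $\rho>1$ they are trivial.
\end{proof}

By \eqref{slow}, when $\rho$ is multiplied by a bounded factor, $\mu$ changes by $O(\alpha)$, $U$ changes by $O(\alpha Re^\mu)$, and $G$ and $\eta$ change by bounded factors (we take $K\alpha\le1$). We use this without further comment. We also record that
\begin{equation}\label{Wsup}
|W(y)|\le4\alpha|y|^\alpha e^{\mu(y)}\quad(|y|\le900),\qquad e^{\mu(y)}\le e^{\mu(\rho)}\max(1,\rho/|y|)^{3\alpha}.
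\end{equation}

Let $\langle f\rangle_\rho$ be the $C^\alpha$ seminorm of $f$ on the shell $S_\rho=\{\rho/2\le|x|\le2\rho\}$, and set
\[
\Lambda_\rho=\alpha e^{\mu(\rho)}+\langle W\rangle_{\rho/2}+\langle W\rangle_\rho+\langle W\rangle_{2\rho}.
\]

\begin{lemma}\label{lemvel}
We have $|b|\le C\alpha$ on $B_{800}$. There is $U_0(t)$ with $|U_0|\le C\alpha$ such that
\begin{equation}\label{key}
|v-(U+U_0)Ax|\le C\alpha\rho^{1+\alpha}e^\mu\qquad(0<\rho\le400).
\end{equation}
In particular, $|v-UAx|\le C\alpha\rho G$ there. For $0<\rho\le100$,
\begin{gather}
|\kappa-U|\le C\eta G,\label{kappasup}\\
\langle\kappa\rangle_\rho\le Ce^\mu,\qquad\langle\nabla v\rangle_\rho\le C_\alpha\Lambda_\rho,\label{shell}\\
|\nabla v-UA|\le CG\Big(1+\log\frac{\Lambda_\rho}{\alpha e^\mu}\Big).\label{gradv}
\end{gather}
\end{lemma}

\begin{proof}
Write $b=\BS[W1_{B_{900}}]+H_0$. By \eqref{Wsup}, $|W(y)|\le C\alpha|y|^{-1/2}$ on $B_{900}$, so the first term is $O(\alpha)$. The field $H_0$ is curl free and divergence free in $B_{900}$, hence harmonic there. By \eqref{H2}, it is $O(\alpha)$ in $C^2(B_{800})$. This bounds $b$.

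To estimate $v=b(x)-b(0)$, split the integral at $|y|=2\rho$. By \eqref{Wsup}, the inner part contributes at most
\[
C\int_{|y|<2\rho}|W(y)|\big(|x-y|^{-2}+|y|^{-2}\big)dy\le C\alpha\rho^{1+\alpha}e^\mu.
\]
Expand the outer part and $H_0$ to first order at the origin. The remainder is at most
\[
C\rho^2\int_{2\rho<|y|<900}|W(y)|\,|y|^{-4}dy+C\alpha\rho^2\le C\alpha\rho^{1+\alpha}e^\mu.
\]
The gradient at the origin of each of these two fields is symmetric and trace free, and commutes with rotations about the axis. So it is a multiple of $A$. On the axis, the third component of $\BS[fe_\theta]$ equals $\frac1{4\pi}\int r(y)f(y)|x-y|^{-3}dy$. Differentiating in $x_3$, we find that the multiple for the outer part is the integral defining $U$, taken over $2\rho<|y|<900$. Let $U_0$ be the same integral over $1<|y|<900$, plus the multiple for $H_0$. Then $|U_0|\le C\alpha$, and the total multiple is $U+U_0+O(\alpha\rho^\alpha e^\mu)$. This proves \eqref{key}.

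In the rest of the proof $U,\mu,G,\eta$ are evaluated at a fixed radius $\rho\le100$. If $|x|=\rho$ and $r\ge\rho/10$, then \eqref{kappasup} follows from \eqref{key}. Otherwise let $Q=B((0,0,x_3),\rho/2)$. For $y\in Q$ we have $|y_3|\ge|y|/4$, so \eqref{A1} gives
\[
\omega_\theta(y)=\lambda\,r(y)^\alpha+f(y),\qquad|f(y)|\le C\alpha e^\mu r(y)^\alpha\big(\eta+|x-y|\big),
\]
with the constant $\lambda=-2\alpha e^\mu\chi(\rho)\sgn x_3$. The shear flow $\Sigma=-\lambda r^{1+\alpha}e_3/(1+\alpha)$ has vorticity $\lambda r^\alpha e_\theta$ and no radial component. The axisymmetric field
\[
H_1(y)=v(y)-(U+U_0)Ay-\Sigma(y)-\BS[f1_Qe_\theta](y)
\]
is harmonic in $Q$, and by \eqref{key} it is $O(\alpha\rho^{1+\alpha}e^\mu)$ there. Its horizontal part vanishes on the axis, so the interior gradient estimate gives $|H_1(x)\cdot e_r|\le C\alpha Gr$. By Lemma \ref{lemkappa},
\[
|\kappa_{f1_Q}(x)|\le C\alpha e^\mu\big(\eta\alpha^{-1}\rho^\alpha+\rho^{1+\alpha}\big)\le C\eta G.
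\]
This proves \eqref{kappasup}.

Finally, let $\psi$ be a radial cutoff at scale $\rho$ that equals $1$ for $\rho/3\le|y|\le3\rho$ and is supported in $\rho/4\le|y|\le4\rho$. Write
\[
v(y)=(U+U_0)Ay+\BS[\psi W](y)+H_2(y).
\]
In $\rho/3<|y|<3\rho$ the field $H_2$ is harmonic and $O(\alpha\rho^{1+\alpha}e^\mu)$. Interior estimates, together with \eqref{kappaformula} near the axis, give
\[
\sup_{S_\rho}|\nabla H_2|\le C\alpha G,\qquad\langle\nabla H_2\rangle_\rho+\langle r^{-1}H_2\cdot e_r\rangle_\rho\le C\alpha e^\mu.
\]
We have $|\psi W|\le C\alpha e^\mu r^\alpha$ and $[\psi W]_\alpha\le C\Lambda_\rho$. Hence \eqref{shell} follows from Lemma \ref{lemkappa} and \eqref{schauder}. To get \eqref{gradv}, apply \eqref{logest} with $(\ell/\rho)^\alpha=\alpha e^\mu/\Lambda_\rho$.
\end{proof}

Since $|v|\le C\alpha$ on $B_{800}$, a particle that is in $B_{99}$ at time $t\le t_1$ has moved by at most $C\alpha$, and so has stayed in $B_{100}$. The next lemma is the central point of the argument: $F$ is a bounded clock for all such particles.

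\begin{lemma}\label{lemclock}
Let $X(s)$, $0\le s\le t$, be a trajectory of $v$ with $0<|X(t)|\le99$, and let $m(s)=\int_0^sU(X(s'),s')\,ds'$. Along $X$,
\begin{equation}\label{clock}
|v\cdot\nabla\mu|\le C\alpha G,\qquad\int_0^tG\,ds\le10,\qquad\int_0^t\eta G\,ds\le\frac2K\,\eta(X(t),t).
\end{equation}
The function $m$ is nondecreasing, and
\begin{equation}\label{mest}
\begin{gathered}
\mu(X(s),s)=(1-\alpha)m(s)+O(\alpha),\qquad\int_0^t|\kappa-U|\,ds\le C,\\
\int_0^t|\nabla v-UA|\,ds\le C\alpha^{-1/2}+C\alpha^{1/2}m(t).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
By Lemmas \ref{lemscalar} and \ref{lemvel},
\[
|v|\big(|\nabla\mu|+|\nabla F|\big)\le C\alpha J\,(U+\alpha G)\le C\alpha G.
\]
Hence $D_tF\ge G/2$ almost everywhere along $X$ if $\alpha$ is small, and consequently $D_t\eta\ge K\eta G/2$. As $0\le F<5$, this gives \eqref{clock}. For \eqref{mest}, integrate $D_t\mu=(1-\alpha)U+O(\alpha G)$, \eqref{kappasup} and \eqref{A2}.
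\end{proof}

To estimate H\"older seminorms we need to follow pairs of particles.

\begin{lemma}\label{lempair}
Let $\rho\le25$, and let $X,Y$ be trajectories that end at distinct points $x,y\in S_\rho$ at time $t$. Put $E=e^{\mu(\rho,t)}$, and let $m$ be associated with $X$. Then $C^{-1}E\le e^{m(t)}\le CE^{1+2\alpha}$. For $s\le t$ and all $\rho'$ between $|X(s)|$ and $|Y(s)|$,
\begin{equation}\label{pair1}
|\mu(\rho',s)-m(s)|\le C+C\alpha\log E,\qquad|X(s)-Y(s)|^\alpha\le CE^{C\alpha}|x-y|^\alpha.
\end{equation}
If $|p|\le3$ and $\langle f\rangle_{\rho'}\le ae^{p\mu(\rho',s)}$ for all $\rho'\le2\rho+1$, then
\begin{equation}\label{pair2}
|f(X(s))-f(Y(s))|\le Ca\,\alpha^{-1}e^{pm(s)}E^{C\alpha}|x-y|^\alpha.
\end{equation}
\end{lemma}

\begin{proof}
The bounds on $m(t)$ follow from \eqref{mest}, and they hold for $Y$ as well. Since $|v|\le|x|(2U+C\alpha G)$, both $\log|X(s)|$ and $\log|Y(s)|$ are within $C(1+\log E)$ of $\log\rho$. The first inequality in \eqref{pair1} now follows from \eqref{slow} and \eqref{mest}.

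Let $d=|X-Y|$ and $\Gamma=U+\alpha^{-1/2}(1+\alpha\mu)G$. Then
\[
|d'|\le C\big(\Gamma(X)+\Gamma(Y)\big)\,d.
\]
Indeed, if $d\le\frac14\max(|X|,|Y|)$ we apply \eqref{A2} on the segment from $X$ to $Y$, and otherwise we bound $v(X)$ and $v(Y)$ separately. By Lemma \ref{lemclock}, $\log(d(s)/d(t))\le C\log E+C\alpha^{-1/2}$. This gives the second inequality in \eqref{pair1}.

If $|X(s)|/|Y(s)|\in[1/2,2]$, the two points lie in one shell. If not, they can be joined in at most $C(1+\log E)\le C\alpha^{-1}E^\alpha$ steps, each of length at most $4d(s)$ and with both ends in a shell $S_{\rho'}$, with $\rho'$ as above. In both cases \eqref{pair2} follows from \eqref{pair1}.
\end{proof}

We can now control the swirl. The bounds for $Z$ are crude, but the decay of $\sigma$ makes up for this.

\begin{lemma}\label{lemswirl}
For $0<\rho\le10$,
\[
|\sigma|\le C\delta e^{-2\mu},\qquad|Z|\le C_\alpha\delta e^{9\mu/8},\qquad\langle Z\rangle_\rho\le C_\alpha\delta e^{5\mu/2},\qquad\langle W\rangle_\rho\le Ce^{(1+C\alpha)\mu}.
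\]
The last bound holds for all $\rho\le200$.
\end{lemma}

\begin{proof}
By \eqref{H1}, at $t=0$ the $C^\alpha(B_{1000})$ norms of $\sigma$ and $Z$ are at most $C\delta$, and that of $W$ is at most $C\alpha$. Consider the linear equations $h'=\kappa h$, $h'=-2\kappa h$ and $h'=(\nabla v)h$ along a trajectory. Recall that $U\ge0$ and that the largest eigenvalue of $A$ is $1$. By \eqref{mest}, the solution operators from time $s$ to time $t$ are bounded respectively by
\begin{equation}\label{prop}
Ce^{m(t)-m(s)},\qquad Ce^{-2(m(t)-m(s))},\qquad C_\alpha e^{m(t)-m(s)}e^{C\sqrt\alpha\,m(t)}.
\end{equation}
This proves the bounds on $|\sigma|$ and $|Z|$, in fact for $\rho\le99$.

Let $M$ be the supremum of $e^{-5\mu/4}\langle W\rangle_\rho$ over $\rho\le10$ and $t\le t_1$. It is finite because $t_1<T^*$. By \eqref{H3}, $\langle W\rangle_\rho\le\alpha^2$ for $10\le\rho\le200$. So \eqref{shell} gives
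\begin{equation}\label{gradM}
\langle\nabla v\rangle_\rho\le C_\alpha(1+M)e^{5\mu/4}\qquad(\rho\le100).
\end{equation}
Take $X,Y$ as in Lemma \ref{lempair}, and write $\Delta f=f(X)-f(Y)$. By \eqref{system},
\begin{align*}
(\Delta\sigma)'&=-2\kappa(X)\Delta\sigma-2\sigma(Y)\Delta\kappa,\\
(\Delta Z)'&=\nabla v(X)\Delta Z+(\Delta\nabla v)Z(Y),\\
(\Delta W)'&=\kappa(X)\Delta W+W(Y)\Delta\kappa-2e_3\times\Delta(\sigma Z).
\end{align*}
We apply Duhamel's formula with \eqref{prop}. The initial differences and the values at $Y$ are estimated with \eqref{pair1}. The differences $\Delta\kappa$ and $\Delta\nabla v$ are estimated with \eqref{pair2}, using \eqref{shell} and \eqref{gradM}. For $\rho\le25$ and small $\alpha$, the first two equations give
\begin{align*}
\langle\sigma\rangle_\rho&\le C_\alpha\delta E^{C\alpha}e^{-2m(t)}\Big(1+\int_0^te^{m(s)}ds\Big)\le C_\alpha\delta E^{-1/2},\\
\langle Z\rangle_\rho&\le C_\alpha\delta(1+M)E^{C\sqrt\alpha}e^{m(t)}\Big(1+\int_0^te^{(-1+\frac54+\frac98)m(s)}ds\Big)\le C_\alpha\delta(1+M)E^{5/2}.
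\end{align*}
Combining these with the bounds on $|\sigma|$ and $|Z|$, we get at all times $t\le t_1$
\[
\langle\sigma Z\rangle_\rho\le C_\alpha\delta^2(1+M)e^\mu\qquad(\rho\le25).
\]
Now let $\rho\le10$. In the third equation use \eqref{pair2} with $p=1$ for both $\kappa$ and $\sigma Z$. Since $|W(Y)|\le C\alpha G(Y)$,
\[
\langle W\rangle_\rho\le CE^{C\alpha}e^{m(t)}\Big(\alpha+\int_0^tG(Y(s),s)\,ds+C_\alpha\delta^2(1+M)\Big)\le\big(C+C_\alpha\delta^2(1+M)\big)E^{1+C\alpha}.
\]
As $1+C\alpha\le5/4$, this implies $M\le C+C_\alpha\delta^2(1+M)$. For small $\delta$ we conclude that $M\le C$, and the remaining bounds follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proplocal}]
We first show that the assumptions made on $[0,t_1]$ improve themselves. By Lemma \ref{lemvel}, $|c(t)|\le C\alpha\le1/4$. By Lemma \ref{lemswirl} and \eqref{gradv},
\begin{equation}\label{A2better}
|\nabla v-UA|\le CG\big(\log(1/\alpha)+\alpha\mu\big)\le\tfrac12\alpha^{-1/2}(1+\alpha\mu)G\qquad(0<\rho\le100).
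\end{equation}
We claim also that
\begin{equation}\label{A1better}
|g|\le\tfrac32,\quad\text{and}\quad|g-\chi(\rho)\sgn x_3|\le\tfrac12\eta\ \text{ where }|x_3|\ge\rho/40\qquad(r>0,\ \rho\le900).
\end{equation}
For $5\le\rho\le900$ this follows from \eqref{H3}, which gives $|g|\le\alpha$. Let $\rho\le5$, and let $X$ be the trajectory that ends at $x$ at time $t$. Since $e_3\times Z$ vanishes on the axis, Lemma \ref{lemswirl} gives $|\omega_r|\le C_\alpha\delta r^\alpha e^{5\mu/2}$. Then \eqref{geq}, \eqref{kappasup} and \eqref{clock} yield
\[
|D_tg|\le C_1\eta G+C_\alpha\delta^2
\]
along $X$, where $C_1$ does not depend on $K$. We fix $K=8C_1$. At $t=0$ we have $|g-\Theta\chi|\le C\delta/\alpha$, and $|X(0)-x|\le C\alpha$. So \eqref{clock} gives
\begin{equation}\label{gclose}
\Big|g(x,t)-\chi(\rho)\,\Theta\Big(\frac{X_3(0)}{|X(0)|}\Big)\Big|\le\frac\eta4+C\alpha+C_\alpha\delta\le\frac\eta2,
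\end{equation}
where we used $\eta\ge\sqrt\alpha$. In particular $|g|\le3/2$. Next, by Lemma \ref{lemvel},
\[
D_t\frac{x_3}\rho=-3U\,\frac{r^2}{\rho^2}\,\frac{x_3}\rho+O(\alpha G).
\]
Since $U\ge0$ and $\int G\,ds\le10$, the quantity $|X_3|/|X|$ increases by at most $C\alpha$ over any time interval. Thus if $|x_3|\ge\rho/40$, then $|X_3|\ge|X|/80$ on all of $[0,t]$, and the value of $\Theta$ in \eqref{gclose} is $\sgn x_3$. This proves \eqref{A1better}.

It remains to run the continuity argument. At $t=0$, \eqref{A1} follows from \eqref{H1}, and then \eqref{A2} follows from \eqref{gradv}, whose proof did not use \eqref{A2}. The set of admissible $t_1$ is closed. To see that it is open in $[0,T]$, recall that $u$ is bounded in $C^{1,\alpha}$ on $[0,T]$. Hence $|W|/r^\alpha$, $|\omega_r|/r^\alpha$, $|v|/\rho$, $U$, $\rho|\nabla\mu|$ and $\rho|\nabla F|$ are bounded there, by constants that depend on the solution. It follows that $g$, $\eta$, $\chi(\rho)$ and $x_3/\rho$ are Lipschitz in time along trajectories, uniformly over all trajectories. Also, $\nabla v$, $U$, $\mu$ and $G$ are continuous in time, uniformly in $x$. The margins in \eqref{A2better} and \eqref{A1better}, together with \eqref{H3} for $\rho\ge5$, therefore extend the assumptions beyond $t_1$.

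Thus we may take $t_1=T$. The conclusions follow from Lemmas \ref{lemscalar}, \ref{lemvel} and \ref{lemswirl} and from \eqref{Wsup}, since $e^\mu\le\max(1,\rho^{-3\alpha})$.
\end{proof}

\section{Openness and density of the blow up set}\label{secglue}

We return to fixed coordinates, and fix $\alpha$ and $\delta$ as in Proposition \ref{proplocal}. The next proposition shows that \eqref{H2} and \eqref{H3} hold automatically, even in the presence of a large flow far away.

\begin{proposition}\label{propglue}
Let $V_0\in\mathcal X^\alpha$ satisfy $T^*(V_0)>3$. There are $a_0,\delta_0>0$ such that the conclusions of Theorem \ref{thmopen} hold for every axisymmetric divergence free $u_0$ with
\[
\|u_0-w_0-V_0(\cdot-ae_3)\|\le\delta_0\quad\text{for some }a\ge a_0.
\]
\end{proposition}

\begin{proof}
It suffices to prove the conclusions for large $n$ along an arbitrary sequence
\[
u_0^n=w_0+V_0(\cdot-a_ne_3)+\phi_n,\qquad a_n\to\infty,\quad\|\phi_n\|\to0.
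\]
Let $u^n$ and $V$ be the solutions with data $u_0^n$ and $V_0$. Condition \eqref{H1} holds for large $n$. Let $N>1+\sup_n\|u_0^n\|_{C^1}$ be a constant to be chosen below. Let $I_n$ be the set of $T\in[0,3]\cap[0,T^*(u_0^n))$ such that $u^n$ satisfies \eqref{H2}, \eqref{H3} and
\begin{equation}\label{H4}
\|u^n(t)\|_{C^1(|x|\ge2)}\le N\quad\text{for }t\le T.
\end{equation}
For large $n$ this is a relatively closed interval containing $0$, and Proposition \ref{proplocal} applies on it. We improve the three conditions on $I_n$.

\emph{Step 1: the exterior region.} Let $\mathcal E=\{|x|\ge7/2\}$. The swirl does not change $|x|$, and $|b^n|\le C\alpha$ on $B_{100}$. So a trajectory of $u^n$ that is in $\mathcal E$ at a time $t\in I_n$ has stayed in $\{|x|\ge3\}$, and its length is at most $3N$. If two such trajectories are at distance $d<e^{-3N}$ at time $t$, then by \eqref{H4} their distance was at most $e^{3N}d$ at earlier times. Integrating \eqref{euler} along them, we get for each $\Omega\subset\mathcal E$
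\begin{equation}\label{ext}
\|\omega^n(t)\|_{C^\alpha(\Omega)}\le C_N\|\omega_0^n\|_{C^\alpha(\Omega')}\Big(1+\int_0^t\|u^n(s)\|_{C^{1,\alpha}(|x|\ge2)}ds\Big),
\end{equation}
where $\Omega'=\{|x|\ge3:\operatorname{dist}(x,\Omega)\le3N\}$. By \eqref{interior}, conservation of energy and Proposition \ref{proplocal}, the integrand is at most $C'(1+\|\omega^n(s)\|_{C^\alpha(\mathcal E)})$, with $C'$ independent of $n$. Taking $\Omega=\mathcal E$ and applying Gr\"onwall's inequality, we find
\begin{equation}\label{extbound}
\sup_{t\in I_n}\|u^n(t)\|_{C^{1,\alpha}(|x|\ge2)}\le N'
\end{equation}
with $N'$ independent of $n$.

Now $\curl w_0=0$ for $|x|\ge2$, and $V_0$ decays in $C^{1,\alpha}$. So \eqref{ext} and \eqref{extbound} imply
\begin{equation}\label{H3better}
\sup_{t\in I_n}\|\omega^n(t)\|_{C^\alpha(7/2\le|x|\le1001)}\to0.
\end{equation}
They also give a radius $\ell=\ell(N)$ such that, for large $n$, the $C^\alpha$ norm of $\omega^n(t)$ on $\mathcal E\setminus B(a_ne_3,\ell)$ is at most $1$. By \eqref{interior} and Proposition \ref{proplocal},
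\begin{equation}\label{N1}
\|u^n(t)\|_{C^1(|x|\ge2,\ |x-a_ne_3|\ge\ell+1)}\le N_1\qquad(t\in I_n),
\end{equation}
where $N_1$ depends on neither $n$ nor $N$.

\emph{Step 2: the distant flow.} Let $\tilde u^n=u^n(\cdot+a_ne_3)$. We claim that for every $L$,
\begin{equation}\label{conv}
\sup_{t\in I_n}\|\tilde u^n(t)-V(t)\|_{C^1(B_L)}\to0.
\end{equation}
Suppose that this fails along a subsequence, at times $s_n\in I_n$ with $s_n\to s$. Let $\mathbb P$ be the Leray projection. For a test field $\varphi$,
\[
\Big|\frac d{dt}\int\tilde u^n\cdot\varphi\,dx\Big|\le\|u_0^n\|_{L^2}^2\,\|\nabla\mathbb P\varphi\|_{L^\infty}.
\]
Together with \eqref{extbound} and the Arzel\`a-Ascoli theorem, this shows that a subsequence of $\tilde u^n(\min(t,s_n))$ converges in $C([0,3];C^1_{\rm loc})$. The limit $\tilde u$ is bounded in $C^{1,\alpha}\cap L^2$, and it is a weak solution of the Euler equation on $[0,s]$ with datum $V_0$. Since $\tilde u\cdot\nabla\tilde u$ is bounded in $L^2$, we have $\partial_t\tilde u=-\mathbb P(\tilde u\cdot\nabla\tilde u)$ in $L^2$. The energy estimate for $\tilde u-V$ then gives $\tilde u=V$ on $[0,s]$. This is a contradiction, so \eqref{conv} holds.

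\emph{Step 3: conclusion.} Choose $N>2\big(1+N_1+\sup_{t\le3}\|V(t)\|_{C^1}\big)$. By \eqref{N1} and \eqref{conv}, inequality \eqref{H4} is strict on $I_n$ for large $n$. Next, $\|u_0^n\|_{L^2}^2\to\|w_0\|_{L^2}^2+\|V_0\|_{L^2}^2$. Conservation of energy and \eqref{conv} give, for each $L$ and uniformly on $I_n$,
\[
\|u^n(t)\|_{L^2(B_{1000})}^2\le\|u_0^n\|_{L^2}^2-\|\tilde u^n(t)\|_{L^2(B_L)}^2\le\|w_0\|_{L^2}^2+\|V(t)\|_{L^2(|x|>L)}^2+o(1).
\]
Since $V\in C([0,3];L^2)$, we can choose $L$ so that \eqref{H2} is strict for large $n$. Both \eqref{H2} and \eqref{H4} involve continuous functions of time. Finally, \eqref{H3better} holds on a larger annulus than \eqref{H3}. Integrating \eqref{euler} along trajectories for a short time therefore extends \eqref{H3} beyond any point of $I_n$.

Thus $I_n$ is also relatively open, and $I_n=[0,3]\cap[0,T^*(u_0^n))$. Proposition \ref{proplocal} gives $T^*(u_0^n)\le20/9$, and the integral of $\|\omega^n\|_{L^\infty}$ diverges by the continuation criterion. The trajectory $c(t)$ has bounded speed, so it has a limit $x_*$. The bound away from $x_*$ follows from Proposition \ref{proplocal} and \eqref{extbound}.
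\end{proof}

Both theorems now follow.

\begin{proof}[Proof of Theorem \ref{thmopen}]
Apply Proposition \ref{propglue} with $V_0=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmgeneric}]
Let $\mathcal B$ be the set of data in $\mathcal X^\alpha$ with finite lifespan. It is invariant under translations along the axis. It is also invariant under multiplication by $\epsilon>0$, because $\epsilon u(x,\epsilon t)$ is a solution whenever $u$ is. We must show that every nonempty open set $\mathcal O\subset\mathcal X^\alpha$ contains an interior point of $\mathcal B$.

This is clear if $\mathcal O\subset\mathcal B$. Otherwise $\mathcal O$ contains some $V_0$ with $T^*(V_0)=\infty$. Choose $\epsilon>0$ so that the ball of radius $2\epsilon\|w_0\|$ about $V_0$ lies in $\mathcal O$. By Proposition \ref{propglue} applied to $\epsilon^{-1}V_0$, the field $w_0+\epsilon^{-1}V_0(\cdot-ae_3)$ is an interior point of $\mathcal B$ for large $a$. Hence so is
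\[
V_0+\epsilon\,w_0(\cdot+ae_3)\in\mathcal O.
\]
Since $w_0$ has no swirl, the same argument works in the subspace of fields without swirl.
\end{proof}

\end{document}
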